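# Heegner points and the Hasse principle for two quadrics in six variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Hasse principle for smooth intersections of two quadrics in $\mathbb P^5$ over totally real number fields. Over an arbitrary number field we reduce it to a rank statement for elliptic curves whose $2$-Selmer group has order $8$.

## 1. Introduction

### 1.1. The conjecture of Colliot-Thélène, Sansuc and Swinnerton-Dyer

Let $X\subset\mathbb P^n$ be a smooth complete intersection of two quadrics over a number field $k$. The Hasse principle can fail for $n=4$. It was conjectured in [CSS87, §16] to hold for $n\ge5$, and proved there for $n\ge8$. The case $n=7$ is due to Heath-Brown [HB18], and the case $n=6$ appears in the recent preprint [Pre26].

For smooth $X\subset\mathbb P^5$, the known unconditional results require extra structure, such as a conic on $X$; see [CT23]. Wittenberg [Wi07] treated all $X$ under Schinzel's hypothesis and the finiteness of Tate–Shafarevich groups of elliptic curves. Morgan and Skorobogatov [MS24] removed Schinzel's hypothesis, at the price of assuming finiteness for Jacobians of genus $2$ curves. The $2$-converse theorem for elliptic curves over $\mathbb Q$ [OA26] has made some results of this kind unconditional for special families [CS26].

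### 1.2. Summary of results

**Theorem A.** *Let $X\subset\mathbb P^5$ be a smooth complete intersection of two quadrics over a number field $k$, with points over all completions. Then $X(k)$ is dense in $\prod_vX(k_v)$ in each of the following cases.*

1. *The field $k$ is totally real.*
2. *Every elliptic curve $A$ over a finite extension $F/k$ with $A[2]\subset A(F)$ and $|\mathrm{Sel}_2(A)|=8$ has positive rank.*

Part (1) is unconditional and completes the proof of the conjecture over $\mathbb Q$. Its source of rational points is the following theorem.

**Theorem B.** *Let $A$ be a modular elliptic curve over a totally real field $F$, with $A[2]\subset A(F)$. Assume that*

* *(i) $|\mathrm{Sel}_2(A)|=8$;*
* *(ii) $A$ has reduction type $I_0^*$ at a prime $\mathfrak q\nmid 2\,\mathrm{disc}(F)$, so that exactly one nonzero class $\xi_0\in \mathrm{Sel}_2(A)$ is unramified at $\mathfrak q$;*
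* *(iii) there are places $w_1,w_2\nmid2$ of type $I_2$, split in $F(\sqrt{-1})$, at which $\xi_0$ is unramified and such that $\xi_0(\mathrm{Frob}_{w_1})$ and $\xi_0(\mathrm{Frob}_{w_2})$ generate $A[2]$.*

*Then $A(F)$ has rank $1$.*

*Remark.* Our results fall short in two directions. We have no unconditional statement for fields with a complex place. We also do not treat quartic del Pezzo surfaces, because we need the freedom to vary a hyperplane section.

We pass through twists of genus $2$ Jacobians, as in [Sk10] and [MS24], and use Swinnerton-Dyer's descent method [SS05]. The new geometric step makes the genus $2$ curve bielliptic over a totally real extension of odd degree.

For $F=\mathbb Q$, Theorem B is contained in [OA26], on which we do not rely. Our proof combines supersingular reduction of Heegner points, as in [BD99], with reduction of half-integral weight forms modulo $2$, as in [OS98], and pseudo-characters modulo $2$, as in [Be12].

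### 1.3. Plan of the paper

Section 2 introduces the bielliptic curves. Theorem B is proved in Section 3. Section 4 shrinks Selmer groups by means of auxiliary primes. Sections 5 and 6 construct the extension of odd degree, and Section 7 proves Theorem A.

### 1.4. Notation

We write $K^*/2$ for $K^*/K^{*2}$, $G_K$ for the absolute Galois group, $\delta$ for the Kummer map of multiplication by $2$, and a superscript $c$ for the quadratic twist by $c$.

## 2. Preliminaries on bielliptic curves

### 2.1. Equations for $X$

Write $X=\{Q=Q'=0\}$ with $Q$ nondegenerate. The operator $\theta=Q^{-1}Q'$ has separable characteristic polynomial $P$. Identify $k^6$ with $M=k[\theta]=k[t]/(P)$. For a suitable $\alpha\in M^*$, the values $Q(x)$ and $Q'(x)$ are the coefficients of $\theta^5$ in $\alpha x^2$ and in $\theta\alpha x^2$. Hence
$$X=\{x\in\mathbb P(M):\ \alpha x^2=\Delta(\theta)\text{ for a polynomial }\Delta\text{ of degree}\le3\}.\tag{2.1}$$

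Let $W\subset\mathbb P(M)$ be the locus of invertible $u$ for which
$$p(\theta)=\alpha u^2q(\theta)\tag{2.2}$$
with coprime polynomials $p,q$ of degrees $3$ and $2$. Equation (2.2) imposes two linear conditions on $q$, and two solutions satisfy $pq'=p'q$. So $W$ is open, and $u\mapsto(p,q)$ is an étale map $W\to\mathbb P^3\times\mathbb P^2$. The quintic $R=pq$ is prime to $P$.

Given a root $\rho$ of $p$, define binary quadratic forms
$$q_1=q,\qquad q_2=p/(t-\rho),\qquad q_0=q_2(\rho)q_1-q_1(\rho)q_2 .$$
The roots of $q_0$ are $\rho$ and a second point $\rho'\in\mathbb P^1$. Let $Z$ be the variety of pairs $(u,\rho)$ for which $f=q_0q_1q_2$ is separable. Fix a dense open $W^\circ\subset W$ over which $Z$ is finite étale of degree $3$.

### 2.2. Soluble points

Let $z\in Z(K)$ for a field $K\supset k$, and let $J^c$ be the Jacobian of $cy^2=f(t)$. Put $L=K[\beta]=K[t]/(R)$. Then $H^1(K,J[2])=L^*/K^*L^{*2}$.

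A point of $J^c(K)$ is the class of an effective divisor of degree $2$ minus the canonical class. Its image under $\delta$ is $g(\beta)$, where $g$ is the binary quadratic form vanishing at the $t$-coordinates of the divisor. If $g(\beta)$ is not invertible, this formula holds on those factors of $L$ where it is nonzero [Sc95].

Put $\xi=P(\beta)\in H^1(K,J[2])$. We call $z$ **soluble** if $\xi\in\delta(J^c(K))$ for some $c\in K^*$. For fixed $c$ this asks for a point in a fibre of a smooth proper family. Solubility is therefore an open condition over a complete valued field.

**Lemma 1.** *If $Z(K)$ contains a soluble point, then $X(K)\neq\emptyset$.*

*Proof.* After scaling $g$ we have $g(\beta)P(\beta)=w(\beta)^2$ with $w\ne0$ of degree at most $4$. Thus $w^2-gP=R\Delta$ with $\deg\Delta\le3$. Evaluation at $\theta$ gives $w(\theta)^2=\alpha(uq(\theta))^2\Delta(\theta)$. So $x=w(\theta)/(\alpha uq(\theta))$ satisfies (2.1). ∎

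### 2.3. The elliptic quotient

Moving $\rho,\rho'$ to $0,\infty$ yields a **normal form**, unique up to scaling $t$:
$$f=t\,q_1q_2,\qquad q_i=t^2+b_it+d.$$
Put $d_i=b_i^2-4d$ and $L_i=K[t]/(q_i)$. Modulo squares, $d$ is the resultant of $q_1$ and $q_2$.

Choosing representatives of square norm and dropping the component at $t=0$, we identify $H^1(K,J[2])$ with $L_1^*/2\times L_2^*/2$. Write $\xi=(\epsilon_1,\epsilon_2)$ and $a_i=N_{L_i/K}(\epsilon_i)$.

Over $K'=K[r]/(r^2-d)$, the substitution $U=t+d/t$, $Y=y(t+r)/t^2$ maps our curve to
$$E^c:\quad cY^2=(U+b_1)(U+b_2)(U+2r).$$
It induces an isogeny $\pi:J^c\to \mathrm{Res}_{K'/K}E^c$ with $\hat\pi\pi=2$. The kernel of $\pi$ is generated by the two points of order $2$ given by $q_1$ and $q_2$. So $H^1(K,\ker\pi)$ and $H^1(K,\ker\hat\pi)$ both equal $(K^*/2)^2$.

The first of these groups maps to $H^1(K,J[2])$ by the inclusions $K\subset L_i$. The map from $H^1(K,J[2])$ to the second is given by the two norms. The second maps to $H^1(K',E[2])$ by restriction, if we use the Kummer coordinates $(c(U+b_2),c(U+b_1))$.

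Let $\Lambda\subset(K^*/2)^2$ be the image of $J^c(K)$ in $H^1(K,\ker\hat\pi)$. Then
$$x\in\Lambda\iff x\in\delta(E^c(K')).\tag{2.3}$$
In particular $\Lambda$ contains $(d,1)$ and $(1,d)$, and these classes generate the image of $\ker\pi$. If $K$ is local, the Kummer image for $\pi$ is the complement $\Lambda^\perp$ under the Hilbert symbol.

**Lemma 2.** *Let $K$ be a local field of odd residue characteristic.*

1. *Consider $cY^2=\prod(U-e_i)$ with integral $e_i$, where $c$ and $e_1-e_3$ are units and $e_1-e_2$ is a uniformizer. If the Kummer class of a point is unramified, then its coordinate $c(U-e_3)$ is trivial.*
2. *Let $b_1,b_2$ be integral, let $d,d_1,d_2,b_1-b_2$ be units, and let $c$ be a uniformizer. If $d_1,d_2$ are nonsquares, then $\Lambda=\langle(d,1),(1,d)\rangle$. If $d,d_2$ are nonsquares and $d_1$ is a square, then $\Lambda=\{x: v(x_2)\text{ even}\}$.*

*Proof.* (1) By density we may assume that the point is not $2$-torsion. The elements $U-e_1$ and $U-e_2$ have even valuation and differ by a uniformizer. So both have valuation at most $0$, and their ratio is a square.

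(2) Inertia acts by $-1$ on the $2$-adic Tate module. Hence $J^c(K)/2$ is represented by $J^c(K)[2]$. In the first case this group is $\ker\pi$. In the second case a root $\beta_1$ of $q_1$ gives one more generator, whose image is $(c\beta_1q_2(\beta_1),\,q_2(\beta_1))$. ∎

## 3. Heegner points and modular forms modulo 2

This section proves Theorem B. Its notation is independent of Section 2.

### 3.1. The family of twists

By (i) and the Cassels–Tate pairing, the $2^\infty$-Selmer corank of $A$ is odd. So $A$ has root number $-1$ by [Če16].

We use [FH95, Theorem B]: among the quadratic twists with prescribed components at a finite set of places containing the bad and infinite ones, there is one with $L(1)\ne0$ if the root number is $+1$, and one with $L'(1)\neq0$ if it is $-1$.

The unramified twist at $w_1$ changes the root number. We can therefore choose a totally negative $e$ with $L(A^e,1)\ne0$, which is a unit at $w_1,w_2$ and has valuation $1$ at $\mathfrak q$ and at some odd prime of good reduction. Put $E=A^e$. Then $E$ has good reduction at $\mathfrak q$, some element of $G_F$ acts as $-1$ on $E[2^\infty]$, and $E(F)$ is finite [Zh01].

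Choose a finite set of places $S\not\ni\mathfrak q$ containing the infinite places, the divisors of $2\,\mathrm{disc}(F)$ and the bad places of $E$, such that $\mathrm{Pic}(\mathcal O_S)=0$ and $e\mathcal O_S=\mathfrak q$. By class field theory,
$$\text{an element of }F^*\text{ that is a square on }S\text{ and has even valuation elsewhere is a square.}\tag{3.1}$$

Let $\mathcal N$ be the set of nonzero $n\in\mathcal O_S$ such that $n/e$ is a square at every $v\in S$. A **prime of $n$** is a prime outside $S$ dividing $n$ to an odd power.

At a prime of $n$, the Kummer image of $E^n$ is
$$\delta(E^n[2])=\{\delta_E(T)+\chi_n\otimes T:\ T\in E[2]\},\tag{3.2}$$
where $\delta_E(T)$ is unramified. This subgroup contains no nonzero unramified class. It meets the corresponding subgroup for $n'$ trivially if $n'/n$ is a nonsquare unit.

Let $\mathrm{Sel}_S$ be the group of classes in $H^1(F,E[2])$ that are unramified outside $S$ and lie in the Kummer image of $A=E^e$ on $S$. By reciprocity, such a class is orthogonal at $\mathfrak q$ to $\delta(A[2])$, so it lies in $\mathrm{Sel}_2(A)$. Hence
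$$\mathrm{Sel}_S=\{0,\xi_0\}.\tag{3.3}$$
Every $n\in\mathcal N$ has at least one prime. Otherwise the torsion of $E^n(F)$ would contribute four classes to $\mathrm{Sel}_S$.

**Lemma 3.** *The class $\xi_0$ is nonzero on the group $H\subset G_F$ of elements acting as $\pm1$ on $E[2^\infty]$.*

*Proof.* By Lemma 2(1), $\xi_0(\mathrm{Frob}_{w_i})$ spans the reduction of the line in $T_2E$ fixed by inertia at $w_i$. By (iii) these two lines span $T_2E$. In an adapted basis the two inertia groups act through all matrices $\left(\begin{smallmatrix}1&2*\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\2*&1\end{smallmatrix}\right)$. Together with $-1$, these topologically generate the principal congruence subgroup of level $2$ in $\mathrm{SL}_2(\mathbb Z_2)$.

If $\xi_0$ vanished on $H$, it would therefore factor through $\mathrm{Gal}(F(\mu_{2^\infty})/F)$. The two Frobenius elements fix $\sqrt{-1}$, so they lie in a procyclic subgroup of this group. That contradicts (iii). ∎

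### 3.2. The points

Choose $n_0\in\mathcal N$, squarefree in $\mathcal O_S$, with $L'(E^{n_0},1)\ne0$. Then $L(E/F(\sqrt{n_0}),s)$ has a simple zero at $s=1$. The Gross–Zagier formula [YZZ13, Theorems 1.2 and 1.3] provides:

* a quaternion algebra $B$, split at exactly one real place and at all places outside $S$;
* an element $y_0\in B$ with $y_0^2=n_0$;
* a Shimura curve $\mathrm{Sh}_U$ for $G=B^*/F^*$ and a morphism $\varphi:\mathrm{Sh}_U\to E$,

such that $\varphi$ sends the sum of the Galois orbit of the CM point $[z_{y_0},1]$ over $F(\sqrt{n_0})$ to a point of infinite order. Here $z_y$ is the fixed point of $y$ in the upper half plane.

For $v\notin S$, identify $B_v$ with $M_2(F_v)$ so that $y_0$ is integral. The spherical vector is a test vector [GP91], so we may take $U_v=\mathrm{PGL}_2(\mathcal O_v)$. At the finite places in $S$ we shrink $U$ to a product of torsion-free groups $U_v$.

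For finite $v\in S$, let $\phi_v$ be a $U_v$-invariant, compactly supported, integer-valued function on $\{y\in B_v:\mathrm{tr}\,y=0,\ y^2=n_0\}$. For $v\notin S$, let $\phi_v$ be the indicator function of $M_2(\mathcal O_v)$. Put $\phi=\prod\phi_v$.

For $n\in\mathcal N$ choose $y\in B$ with $y^2=n$, and a finite idele $s$ supported on $S$ with $s^2n=n_0$ there. Let $G_y$ be the centralizer of $y$, and put
$$Y(n)=\sum_{g\in G_y(F)\backslash G(\mathbb A_f)/U}\phi(s\,g^{-1}yg)\,\varphi([z_y,g]),\qquad P(n)=2\big(Y(n)-\overline{Y(n)}\big).$$
The sum is finite. By Shimura reciprocity $Y(n)$ is defined over $F(\sqrt n)$, and the bar denotes conjugation over $F$. Thus $P(n)\in E^n(F)$.

If $\phi_v$ is the indicator of the $U_v$-orbit of $y_0$ for each finite $v\in S$, then $Y(n_0)$ is the orbit sum above. As $E(F)$ is finite, $P(n_0)$ has infinite order. By multilinearity this remains true after replacing each such $\phi_v$ by one of $\phi_v(y)\pm\phi_v(-y)$. We fix this choice, so that every $\phi_v$ is even or odd.

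The $2$-primary torsion of $E^n(F)$ is $E[2]$. Let $m\geq1$ be the largest integer with $P(n)\in2^mE^n(F)$ for all $n\in\mathcal N$. Write $P(n)=2^mP'(n)$ and define
$$\kappa(n)=\delta(P'(n))\in\mathrm{Sel}_2(E^n)/\delta(E^n[2]).$$
Some $\kappa(n)$ is nonzero. It suffices to prove that $\kappa(n)\neq0$ for some $n\in eF^{*2}$.

### 3.3. Modularity

A **test prime** is a prime $\ell\notin S$ whose Frobenius acts as $-1$ on $E[2^{m+1}]$. Let $\mathcal N_\ell$ be the set of $n\in\mathcal N$ that are nonsquare units at $\ell$. For such $n$ the group $E^n[2^{m+1}]$ is rational over $F_\ell$, so $\kappa(n)(\mathrm{Frob}_\ell)\in E[2]$ is well defined.

**Proposition 4.** *For each test prime $\ell$ there is a finite commutative $\mathbb F_2$-algebra $\mathbb T$, generated by the values of a continuous class function $t:G_F\to\mathbb T$ unramified outside $\Sigma=S\cup\{\ell\}$, with*
$$t(\sigma)t(\tau)=t(\sigma\tau)+t(\sigma^{-1}\tau),\tag{3.4}$$
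*and a linear map $\lambda:\mathbb T\to E[2]$ with the following property. Define $T_{\mathfrak n}$ multiplicatively on ideals of $\mathcal O_\Sigma$ by*
$$T_{\mathfrak p}=t(\mathrm{Frob}_{\mathfrak p}),\qquad T_{\mathfrak p^{i+1}}=T_{\mathfrak p}T_{\mathfrak p^i}+T_{\mathfrak p^{i-1}}.$$
*Then $\lambda(T_{(n)})=\kappa(n)(\mathrm{Frob}_\ell)$ for $n\in\mathcal N_\ell$, and $\lambda(T_{\mathfrak n})=0$ for all other ideals $\mathfrak n$.*

*Proof. Step 1: Reduction at $\ell$.* Let $B'$ be the totally definite quaternion algebra that is ramified at $\ell$ and agrees with $B$ at the other finite places. Put $G'=B'^*/F^*$ and $U'=U^\ell U'_\ell$, where $U'_\ell$ is the image of the units of the maximal order. It has index $2$ in $G'(F_\ell)$.

We recall the description of the reduction of CM points from [Ca86, §11] and [CV05, §3]. The curve $\mathrm{Sh}_U$ has good reduction at $\ell$, with supersingular locus $\mathcal X=G'(F)\backslash G'(\mathbb A_f)/U'$. Frobenius acts on $\mathcal X$ through the nontrivial element of $G'(F_\ell)/U'_\ell$. For $n\in\mathcal N_\ell$ there are $y'\in B'$ and $b\in G'(\mathbb A_f^\ell)$ with $b^{-1}y'b=y$, such that $[z_y,g]$ reduces to $[bg^\ell,j]$. The coset $j\in G'(F_\ell)/U'_\ell$ depends only on $g_\ell U_\ell$.

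Only one coset $g_\ell U_\ell$ occurs in $Y(n)$. Fix a nonsquare unit $\nu_\ell\in F_\ell$, and put $\nu_v=n_0$ for finite $v\in S$. The square roots of $\nu_\ell$ in $B'_\ell$ form two $U'_\ell$-orbits, which are exchanged by $-1$. Let $\phi'_\ell$ be $1$ on one orbit and $-1$ on the other, and let $\phi'_v=\phi_v$ for $v\neq\ell$.

Let $V$ be the trace zero part of $B'$, and choose $s$ supported on the finite places of $\Sigma$ with $s^2n=\nu$ there. Since $U_v$ is torsion-free for finite $v\in S$, all stabilizers are trivial. Unfolding shows that $P(n)$ reduces to
$$\pm\sum_{[g]\in\mathcal X}\Big(\sum_{y\in V,\ y^2=n}\phi'(s\,g^{-1}yg)\Big)\,2\varphi([g]).\tag{3.5}$$

*Step 2: A theta series.* Fix a linear form $\lambda_0$ on $E[2]$. Let $\mathcal E$ be the group of points of $E$ over the quadratic extension of the residue field at $\ell$, and let $\mathcal E^-=\ker(1+\mathrm{Frob})$. Since $E[2^{m+1}]\subset\mathcal E^-$, the rule
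$$2^mx\longmapsto\lambda_0(\delta(x)(\mathrm{Frob}_\ell)),\qquad x\in\mathcal E^-,$$
is well defined. Extend it to a homomorphism $\mu:\mathcal E\to\mathbb Q/2\mathbb Z$, and lift $\mu(2\varphi([g]))$ to $a_g\in\mathbb Q$.

For finite $v\in\Sigma$, extend $\phi'_v$ to a Schwartz function on $V_v$ by making it invariant under a small torsion-free compact open group of scalars, and zero elsewhere. The space $V$ is totally positive definite for the norm $-y^2$. For any $s$ supported on the finite places of $\Sigma$, consider
$$\Theta_s=\sum_{[g]}a_g\sum_{y\in V}\phi'(s\,g^{-1}yg)\,\mathbf q^{-y^2}.$$
Every exponent that occurs is, up to the square of a $\Sigma$-unit, of the form $-n$ with $n\in\mathcal N_\ell$. By (3.5), all coefficients are integers. If $s^2n=\nu$, the coefficient of $\mathbf q^{-n}$ is congruent modulo $2$ to $\lambda_0(\kappa(n)(\mathrm{Frob}_\ell))$. The same congruence then holds for the coefficient of $\mathbf q^{-4n}$ in $\Theta_s^4$.

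*Step 3: Passage to $\mathrm{PGL}_2$.* The form $\Theta_1^4$ is a combination of theta series of the $12$-dimensional space $V^4$, which has square discriminant. The Schwartz functions are even at every place and unramified outside $\Sigma$. So $\Theta_1^4$ defines a holomorphic automorphic form of parallel weight $6$ on $\mathrm{SL}_2(\mathbb A)/\mu_2(\mathbb A)$, unramified outside $\Sigma$. Its translate by $\mathrm{diag}(s,s^{-1})$ corresponds to $|s|^6\Theta_s^4$.

Extend this form to $\mathrm{PGL}_2(F)\cdot \mathrm{SL}_2(\mathbb A)\cdot\prod_{v\notin\Sigma}\mathrm{PGL}_2(\mathcal O_v)$ by left and right invariance. This is well defined by (3.1). Extension by zero gives a Hilbert modular form $\Psi$ on $\mathrm{PGL}_2(\mathbb A)$.

Consider the Fourier coefficient of $\Psi$ at an idele that equals $-4\nu$ at the finite places of $\Sigma$ and generates $\mathfrak n$ elsewhere. It vanishes unless $\mathfrak n=(n)$ with $n\in\mathcal N_\ell$. In that case it equals, up to a constant independent of $n$, the coefficient of $\mathbf q^{-4n}$ in $\Theta_s^4$ multiplied by $N\mathfrak n^{-3}$, where $s^2n=\nu$.

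By the usual relation between Fourier coefficients and Hecke operators, these coefficients of $\Theta_s^4$ are the values at $T_{\mathfrak n}$ of a linear form on the Hecke ring away from $\Sigma$. That ring is finite over $\mathbb Z$ and spanned by the $T_{\mathfrak n}$. So the linear form is integral. Let $\mathbb T$ be the reduction of the ring modulo $2$, and obtain $\lambda$ by letting $\lambda_0$ run through a basis.

The Hecke ring acts semisimply. Each eigenform has a two-dimensional $2$-adic Galois representation, unramified outside $\Sigma$, whose determinant is a power of the cyclotomic character [Ta89]. Their traces define $t$. The determinant is $1$ modulo $2$, so (3.4) follows from the Cayley–Hamilton identity. ∎

### 3.4. The support of $\kappa$

**Lemma 5.** *If $\kappa(n)\neq0$, then $\xi_0(\mathrm{Frob}_{\mathfrak p})=0$ for every prime $\mathfrak p$ of $n$.*

*Proof.* Let $\mathfrak p_1,\dots,\mathfrak p_r$ be the primes of $n$. Let $\mathcal H$ be the finite group defined like $\mathrm{Sel}_S$, but with no condition at $\mathfrak p_2,\dots,\mathfrak p_r$. By (3.2), $\kappa(n)$ has a representative $\eta\in\mathcal H$, and this representative is trivial at $\mathfrak p_1$.

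The elements of $G_F$ that act as $-1$ on both $E[2^\infty]$ and $\sqrt n$ generate $H$ together with an inertia group at $\mathfrak p_1$. A class in $\mathcal H$ vanishing on these elements thus vanishes on $H$. It is then unramified outside $S$, hence zero by (3.3) and Lemma 3. By Chebotarev's theorem, there is a finite set $\mathcal L$ of test primes, with $n\in\mathcal N_\ell$ for all $\ell\in\mathcal L$, such that evaluation at their Frobenius elements is injective on $\mathcal H$.

Take a finite Galois extension, unramified outside $S\cup\mathcal L$, which contains all quadratic extensions with this property and through which the functions $t$ for all $\ell\in\mathcal L$ factor. Let $\varpi_j$ generate $\mathfrak p_j$ in $\mathcal O_S$. Choose a new prime $\mathfrak p_1'$ with the same Frobenius as $\mathfrak p_1$ in that extension, and the opposite Frobenius in each $F(\sqrt{\varpi_j})$ for $j\ge2$. Ramification shows that these conditions are independent.

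By class field theory, $\mathfrak p_1'/\mathfrak p_1$ has a generator $x$ that is a square on $S\cup\mathcal L$. Hilbert reciprocity for $(x,\varpi_j)$ shows that $x$ is a nonsquare at $\mathfrak p_j$ for $j\geq 2$.

Put $n'=nx^{v_{\mathfrak p_1}(n)}$. Then $T_{(n')}=T_{(n)}$ for each $\ell\in\mathcal L$. By Proposition 4, the representative of $\kappa(n')$ in $\mathcal H$ is again $\eta$. At $\mathfrak p_j$ for $j\geq 2$, the class $\eta$ therefore lies in two subgroups (3.2) with trivial intersection.

So $\eta$ is trivial at every prime of $n$. It lies in $\mathrm{Sel}_S$, and therefore equals $\xi_0$. ∎

### 3.5. Proof of Theorem B

*Step 1:* Fix $n_1$ with $\kappa(n_1)\neq0$. The last proof shows that $\xi_0$ represents $\kappa(n_1)$. By Lemma 3 there is $\sigma$ acting as $-1$ on $E[2^\infty]$ with $\xi_0(\sigma)\ne0$. By (3.1), we can multiply $\sigma$ by inertia elements outside $S$ so that it negates both $\sqrt{n_1}$ and $\sqrt e$. This gives a test prime $\ell$ with $n_1,e\in\mathcal N_\ell$ and $\lambda\neq0$.

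*Step 2:* By (3.4), $\mathbb T$ is spanned by $1$ and the values of $t$. We have $\lambda(1)=0$, because every element of $\mathcal N$ has a prime. Hence $\lambda\circ t\neq0$.

Let $\Gamma$ be the Galois group of the maximal extension unramified outside $\Sigma$, and let $\Gamma^2$ be the closed subgroup generated by squares. All primes with a generator in $\mathcal N_\ell$ have the same Frobenius in $\Gamma/\Gamma^2$. So $\lambda\circ t$ is supported on $\mathrm{Frob}_{\mathfrak q}\Gamma^2$.

*Step 3:* Suppose that $\xi_0(\sigma)\neq0$. For any $\mathfrak n$, we can represent $\sigma$ to sufficient precision by the Frobenius of a prime not dividing $\mathfrak n$. Lemma 5 then gives $\lambda(t(\sigma)T_{\mathfrak n})=0$. The identity
$$t(\sigma)t(\sigma\tau)=t(\sigma^2\tau)+t(\tau)$$
shows that $\lambda\circ t$ is invariant under the closed normal subgroup $\Gamma'$ generated by these elements $\sigma^2$.

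If $\xi_0(\sigma)$ and $\xi_0(\tau)$ are distinct and nonzero, then $\sigma$, $\tau$ and $\sigma\tau$ have trivial square in $\Gamma/\Gamma'$. So $\sigma$ and $\tau$ commute there. Since $\xi_0$ is surjective, these $\tau$ generate $\Gamma$ for each fixed $\sigma$. The group $\Gamma/\Gamma'$ is thus generated by central elements of order at most $2$, and $\Gamma'=\Gamma^2$.

It follows that $\lambda(T_{\mathfrak q})\neq0$. Hence $\kappa(e)\ne0$ and $A(F)$ is infinite. Its rank is $1$ by (i). ∎

## 4. Auxiliary primes and the Selmer groups of the isogeny

We return to the notation of Section 2. Let $K$ be a local field of odd residue characteristic containing $\sqrt{-1}$. A point of $Z(K)$ has **type $i$** if it has an integral normal form with the following properties. The $\epsilon_j$ are units, and $\xi\in\delta(J^c(K))$ for every unit $c$. Among $d,d_1,d_2,b_1-b_2$, the element listed below is a uniformizer and the others are units.

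| type | uniformizer | further conditions |
|---|---|---|
| 0 | $b_1-b_2$ | $d$ square, $a_1,a_2$ nonsquares |
| 1 | $d_1$ | $a_1$ square, $a_2$ nonsquare |
| 2 | $d_2$ | $a_1$ nonsquare, $a_2$ square |
| 3 | $d$ | $a_1$ square, $a_2$ nonsquare |
| 4 | $d$ | $a_1$ nonsquare, $a_2$ square |
| 5 | none | $d$ square, $E[3]$ irreducible for one choice of $r$ |

**Proposition 6.** *Let $F$ be a number field. Let $z\in Z(F)$ be soluble over every completion and have type $i$ at a place $w_i$, for $0\le i\le4$. Then there is $c\in F^*$ such that*

1. *$\xi\in\mathrm{Sel}_2(J^c)$ and $|\mathrm{Sel}_2(J^c)|\le8$;*
2. *$E^c$ over $F'=F(\sqrt d)$ satisfies conditions (i)–(iii) of Theorem B.*

*Proof.* The table shows that $d,d_1,d_2,a_1,a_2$ are independent in $F^*/2$.

Let $S$ be a finite set containing the $w_i$ and all infinite, even and bad places. For $v\in S$ choose $c_v$ with $\xi\in\delta(J^{c_v}(F_v))$. At $w_i$ we take a unit for the local normal form. Let $\mathcal S\subset(F^*/2)^2$ be the Selmer group with conditions $\Lambda_v$ on $S$ and unramified conditions elsewhere. Let $\mathcal S^*$ be the dual Selmer group.

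At $w_1$ the element $d$ is a square. The curve $E$ has type $I_2$ for one choice of $r$ and good reduction for the other. By (2.3) and Lemma 2(1), and since $(a_1,a_2)\in\Lambda_{w_1}$, we get
$$\Lambda_{w_1}=\{(1,\text{unit})\},\qquad\text{and likewise}\qquad\Lambda_{w_2}=\{(\text{unit},1)\}.\tag{4.1}$$
This holds for both unit classes of the twisting parameter. Similarly, an unramified $x\in\Lambda_{w_0}$ satisfies $x_1x_2=1$.

We now enlarge $S$ by primes $\mathfrak p$ at which $\xi$ is locally trivial, always taking $c_{\mathfrak p}$ to be a uniformizer.

*Step 1:* Use primes at which $d,a_1,a_2$ are squares and $d_1,d_2$ are not. There $\Lambda_{\mathfrak p}=0$ by Lemma 2(2). By Chebotarev's theorem, finitely many of them force both coordinates of every $x\in\mathcal S$ into $\langle d,d_1d_2,a_1,a_2\rangle$. Then (4.1) gives $x_i\in\langle d,a_i\rangle$, and the condition at $w_0$ gives
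$$\mathcal S=\langle(d,1),(1,d),(a_1,a_2)\rangle.\tag{4.2}$$

*Step 2:* Suppose that $y\in\mathcal S^*$ has $y_1\notin\langle d_1,dd_2,a_1,a_2\rangle$. The Galois closure of $L_1(\sqrt{\epsilon_1})$ has maximal abelian subfield $F(\sqrt{d_1},\sqrt{a_1})$. So there is a prime $\mathfrak p$, split in this closure, at which $a_2$ is a square and $d,d_2,y_1$ are not.

By Lemma 2(2), adding $\mathfrak p$ relaxes the condition for $\mathcal S$ by one dimension. It also removes $y$ from $\mathcal S^*$. The Poitou–Tate sequence for a change of local conditions, as in [ÇS13, §2.3], shows that $\mathcal S$ is unchanged.

We repeat this, and do the same with the indices exchanged. In the end $y_1\in\langle d_1,dd_2,a_1,a_2\rangle$ for all $y\in\mathcal S^*$. By (4.1), $y_1$ is unramified at $w_2$, which excludes $dd_2$. Orthogonality to $(d,1)$ at $w_3$ and $w_4$, where $d_1$ is a square, gives $y_1\in\langle d_1\rangle$. By symmetry,
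$$\mathcal S^*\subset\langle(d_1,1),(1,d_2)\rangle.\tag{4.3}$$

*Step 3:* Put $\omega(x)=\prod_{v\in S}(c_v,x)_v$. At a prime where $d,d_1,d_2$ are nonsquares and $a_1,a_2$ are squares, $\Lambda$ is the unramified subgroup. Adding such a prime changes $\omega(d)$ and preserves $\mathcal S$ and $\mathcal S^*$.

For $i=1,2$, multiplying $c_{w_i}$ by a nonsquare unit changes only $\omega(d_i)$ among our three signs. It preserves the Selmer groups by (4.1). So we can arrange $\omega(d)=\omega(d_1)=\omega(d_2)=-1$.

By Dirichlet's theorem, choose $c$ in the square classes $c_v$ whose divisor outside $S$ is one large prime $\mathfrak q$. By reciprocity, $d,d_1,d_2$ are nonsquares at $\mathfrak q$. Thus $\mathcal S$ and $\mathcal S^*$ are the Selmer groups of $\hat\pi$ and $\pi$ for the twist by $c$.

*Step 4:* There are exact sequences
$$\mathcal S^*\to\mathrm{Sel}_2(J^c)\to\mathcal S,\qquad \mathcal S\to\mathrm{Sel}_2(E^c/F')\to\mathcal S^*.$$
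By (4.3) the first map in the left sequence is zero. By (4.2) the first map in the right sequence has image of order $2$. Both $2$-Selmer groups therefore have order at most $8$.

The class $\xi$ satisfies all local conditions away from $\mathfrak q$. By reciprocity it is orthogonal at $\mathfrak q$ to $\delta(\ker\pi)$, which is the whole Kummer image there. This proves (1).

The curve $E^c$ has type $I_0^*$ above $\mathfrak q$. Its Selmer group contains the torsion classes and the nonzero class $\xi_0=(a_1,a_2)$, which is unramified there. The places of type $I_2$ above $w_1$ and $w_2$ satisfy (iii). ∎

## 5. Three local constructions

### 5.1. Points of each type

**Lemma 7.** *For almost all $v$ that split completely in $k(\mu_{12})$ and in $M[\sqrt\alpha]$, each type occurs on a nonempty open subset of $Z(k_v)$.*

*Proof.* Choose $b_1,b_2,d$ as in the table. For type $5$ we need a reduction with full $2$-torsion and irreducible $3$-torsion. It exists by Chebotarev's theorem for the Legendre family, whose geometric monodromy modulo $3$ is $\mathrm{SL}_2(\mathbb F_3)$.

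Put $R_0=tq_1q_2$. Choose a unit $h$ of $\mathcal O_v[t]/(R_0)$ whose norms from $L_1,L_2$ have the classes prescribed for $a_1,a_2$, and with $h(0)$ in the class of their product. Inspection of $R_0$ modulo $v$ shows that this is possible for each type.

For each monic irreducible factor $\mathfrak f$ of $R_0$ modulo $v$, let $\mu_{\mathfrak f}$ be the quadratic character of $h$ modulo $\mathfrak f$. These signs determine $h$ up to squares. Their product, taken with multiplicities, is $1$. By Weil's bound, we can prescribe the quadratic characters of the values of boundedly many distinct monic irreducible polynomials.

Given a unit $c$, choose $t_1$ with $cR_0(t_1)$ a square unit. Then choose $t_2$ such that $\mathfrak f(t_1)\mathfrak f(t_2)$ has character $\mu_{\mathfrak f}$ for all $\mathfrak f$. Both $t_1$ and $t_2$ lift to $cy^2=R_0(t)$. Hence $h\in\delta(J^c(k_v))$.

Let $\theta_1,\dots,\theta_6\in k_v$ be the roots of $P$. Choose a unit $s'$ such that the polynomials $\mathfrak f(t+s'\theta_i)$ are pairwise coprime. Choose $s$ such that $\mathfrak f(s+s'\theta_i)$ has character $\mu_{\mathfrak f}$ for $i=1$ and character $1$ for $i>1$.

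For $R(t)=R_0(s't+s)$, the element $R(\theta)/\alpha$ is a square. We obtain a point of $Z(k_v)$ with normal form $R_0$ and $\xi=h$. All conditions defining the type are open. ∎

### 5.2. The boundary

**Lemma 8.** *Let $K$ be the fraction field of a strictly henselian discrete valuation ring containing $k$. If the image of $z\in Z(K)$ in $\mathbb P(M)$ specializes to a point of codimension at most $1$, then $z$ is soluble.*

*Proof.* Square classes in $K$ and in its finite extensions are determined by valuations. Scale $u$ and the pair $(p,q)$ to be primitive, and denote reduction by a bar. At most one coordinate $\bar u_i$ vanishes, so (2.2) shows that $\bar p$ and $\bar q$ are nonzero.

Suppose that $j$ roots of $P$ are roots of $\bar q$, and hence of $\bar p$. Then $\bar u$ is determined up to finitely many choices by $(\bar p,\bar q)$ and $j$ further coordinates. Counting dimensions gives $4\le(5-2j)+j$, so $j\le1$.

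If $j=0$, no root of $P$ is a multiple root of $\bar R$, since that condition has codimension $2$. Each $R(\theta_i)$ has even valuation. Hence $P(\beta)$ has even valuation at every root of $R$, and $\xi=0$.

If $j=1$, then $(\bar p,\bar q)$ is generic among the pairs with a common root $\theta_i$, and the corresponding coordinate of $\bar u$ is transcendental over this pair. The roots $\beta_1$ of $q$ and $\beta_2$ of $p$ that reduce to $\theta_i$ therefore satisfy
$$v(\beta_1-\theta_i)=v(\beta_2-\theta_i)=v(\beta_1-\beta_2)=:e.$$
The class $\xi$ has valuation $e$ at $\beta_1,\beta_2$ and $0$ at the other roots. Let $t_2$ be an integral element with general reduction.

If $\rho=\beta_2$, then $\rho'$ reduces to the other root of $\bar q$. So $f(\theta_i)$ and $f(t_2)$ are squares, and $g=(t-\theta_i)(t-t_2)$ represents $\xi$.

If $\rho\ne\beta_2$, the formula for $q_0$ gives $v(\rho'-\beta_1)=v(\rho'-\beta_2)=e$. Then $g=(t-\rho')(t-t_2)$ represents $\xi$. ∎

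### 5.3. A degeneration over the function field of $X$

Fix $u_0\in M$ representing a point of $W^\circ$. Let $\mathcal G$ be the affine space of polynomials
$$\gamma(s)=u_0s^6+u_1s^5+\dots+u_6,\qquad u_1,\dots,u_6\in M.$$
For $\gamma\in\mathcal G$, pull back $Z|_{W^\circ}$ along $\gamma:\mathbb P^1\to\mathbb P(M)$. Let $C_\gamma$ be the smooth completion, $\mathfrak M$ its boundary, and $D$ three times the fibre over $s=\infty$. Thus $\deg D=9$.

**Lemma 9.** *Put $K=k(X)$ and $\mathcal K=K((\varepsilon))$. There is $\gamma\in\mathcal G(\mathcal K)$, generic over $k$, such that $C_\gamma$ is geometrically connected and*
$$D+\mathrm{div}(h)=3z+16y\tag{5.1}$$
*for a function $h$ and divisors $z,y$ disjoint from $\mathfrak M$. Here $z$ is effective, and each of its points is soluble over its residue field and has square $d$.*

*Proof.* Let $x$ be the generic point of $X$, and write $\alpha x^2=\Delta(\theta)$. The map $x\mapsto\Delta$ is a finite surjection onto $\mathbb P^3$. So $\Delta$ is a separable cubic prime to $P$. Over $\tilde K=K[\tau]/(\Delta)$, write $\Delta=(t-\tau)q$.

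Choose a linear polynomial $l$ with $l(\tau)$ invertible, such that $(\tau-t)\,l\,P$ is an invertible square modulo $q$. Put $\eta=l(\tau)P(\tau)\varepsilon^2$ and
$$p=(t-\tau)(t-\tau-9\eta)(t-\tau-16\eta).$$
Modulo $\varepsilon$, equation (2.2) has the solution $u=(\theta-\tau)^2/(\alpha x)$. It lifts by Hensel's lemma.

Take $\rho=\tau$. Then $\rho'=\tau+25\eta+O(\eta^2)$. The differences between $\rho'$ and the three roots of $p$ have leading terms $25\eta$, $16\eta$ and $9\eta$. So for $g=(\rho'-t)l$, the element $g(\beta)P(\beta)$ is a square.

One root of $g$ is a Weierstrass point, and the other lifts to a suitable twist. Hence $(u,\rho)$ is soluble. The resultant of $q_1$ and $q_2$ reduces to $q(\tau)^2$, so $d$ is a square.

We can prescribe $\gamma$ modulo $\Delta(s)^2$. Choose it over $K[[\varepsilon]]$ with $\gamma(\tau)=u$, and such that its associated cubic $p_s$ has invertible derivative $\partial p_s(\tau)/\partial s$ at $s=\tau$. This is possible since $W\to\mathbb P^3\times\mathbb P^2$ is étale. A small perturbation makes $\gamma$ generic over $K$ and preserves all these properties. The point $(u,\rho)$ becomes a divisor $z$ of degree $3$.

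Let $\mathcal C$ be the normalization of $\mathbb P^1_{K[[\varepsilon]]}$ in $C_\gamma$. Near $s=\tau$ it is given by $p_s(t)=0$. Its special fibre is smooth there and totally ramified over $s=\tau$. In particular $C_\gamma$ is geometrically connected.

The Cartier divisor $\{\Delta(s)=0\}-3z$ restricts to zero on the special fibre. By the Kummer sequence and proper base change, its class is divisible by $16$ in $\mathrm{Pic}(\mathcal C)$. Since $\{\Delta(s)=0\}\sim D$, we obtain (5.1). ∎

## 6. A closed point of odd degree

We adapt Salberger's use of closed points [Sa88] and Moret-Bailly's construction of points with prescribed local behaviour [MB89]. The compact class groups below are in the spirit of [Wi12].

Call a point of $C_\gamma\setminus\mathfrak M$ over a finite extension $K/k_v$ **good** if it is soluble, and if moreover $d>0$ when $K=\mathbb R$. A divisor over $k_v$ is **admissible** if it is an integer combination of push-forwards of good points.

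The class $\xi$ is killed by an étale algebra of degree $16$, and over $\mathbb R$ by passing to $\mathbb C$. Hence $16y$ is admissible for every divisor $y$ disjoint from $\mathfrak M$.

### 6.1. The choice of a curve

**Proposition 10.** *Suppose that $X$ is everywhere locally soluble. There exist $\gamma\in\mathcal G(k)$ with $C=C_\gamma$ geometrically connected, finite Galois extensions $K_x/k(x)$ for $x\in\mathfrak M$, a finite set of places $S$ containing the infinite ones, and functions $h_v\in k_v(C)^*$ for $v\in S$, invertible on $\mathfrak M$, with the following properties.*

1. *Outside $S$, the data $C,\mathfrak M,K_x$ have good reduction and $D$ stays disjoint from $\mathfrak M$. A local point of $C\setminus\mathfrak M$ is soluble if its reduction avoids $\mathfrak M$, or is a prime of some $k(x)$ that splits completely in $K_x$.*
2. *Each divisor $D+\mathrm{div}(h_v)$ is admissible.*
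3. *For each $x\in\mathfrak M$, the idele $(h_v(x))_{v\in S}$ has trivial Artin symbol in $\mathrm{Gal}(K_x/k(x))$.*
4. *Each of the six types occurs in $C(k_v)$ for some $v\in S$.*

*Proof. Step 1:* Consider the generic curve over $k(\mathcal G)$. The evaluation map $(\gamma,s)\mapsto\gamma(s)$ is smooth. So Lemma 8 applies at each $x\in\mathfrak M$.

Some twist of the $2$-covering given by $\xi$ therefore has a section over a punctured étale neighbourhood of $x$. We may assume that the residue field $K_x$ of this neighbourhood is Galois. Spread these data out over an open subset of $\mathcal G$. For each specialization, (1) then holds for all large $S$, by Lang's theorem and Hensel's lemma.

Let $\mathcal Y$ be the finite group of tuples $\chi=(\chi_x)$ of characters of the Galois groups of the $K_x$. Let $\mathcal Y_0$ be the subgroup on which $\sum_x\mathrm{cor}(\chi_x)$ vanishes in $H^1(k(\mathcal G),\mathbb Q/\mathbb Z)$.

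*Step 2:* The data of Lemma 9, including the points witnessing solubility and the square root of $d$, are defined over a finitely generated subfield of $\mathcal K$. Let $\mathcal F$ be a smooth projective model of this subfield. It dominates $\mathcal G$.

Specialization at $\varepsilon=0$ gives a rational map $X\dashrightarrow\mathcal F$. The group $\mathrm{Br}(X)$ consists of constant classes. So the local points of $X$ yield an adelic point of $\mathcal F$ orthogonal to $\mathrm{Br}(\mathcal F)$.

On a small open $\mathcal F^\circ$, smooth over $\mathcal G$, we have Brauer classes
$$o_\chi=\sum_x\mathrm{cor}(\chi_x,h(x)),\qquad \chi\in\mathcal Y_0.$$
Harari's formal lemma [Ha94, 2.6.1] gives an arbitrarily large finite set $S_1$ and points $m_v\in\mathcal F^\circ(k_v)$ such that
$$\sum_{v\in S_1}\mathrm{inv}_v\,o_\chi(m_v)=0\qquad\text{for all }\chi\in\mathcal Y_0.$$
We take $S_1$ so large that the points above $u_0$ are soluble at all other places.

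*Step 3:* Choose six places outside $S_1$ as in Lemma 7. At each of them choose a local point of $\mathcal G$ whose curve contains a point of the corresponding type.

By Hilbert's irreducibility theorem with weak approximation [Ek90], there is $\gamma\in\mathcal G(k)$ close to these points and to the images of the $m_v$, which preserves the Galois group of a common Galois closure of the $K_x$. Then $\mathcal Y_0$ is still the kernel of corestriction after specialization.

By smoothness we can move each $m_v$ slightly so that it lies over $\gamma$. For $v\in S_1$ let $h_v$ be the specialization of $h$ at $m_v$. Property (2) follows from (5.1).

*Step 4:* At places outside $S_1$, any constant $h_v$ satisfies (2). The Artin symbols in (3), summed over $S_1$, define a character of $\mathcal Y/\mathcal Y_0$. This quotient embeds in $H^1(k,\mathbb Q/\mathbb Z)$. By Chebotarev's theorem, we can cancel the character by taking $h_v$ to be a uniformizer at one further place.

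Finally enlarge $S$, with $h_v=1$ at the new places, until (1) and (4) hold. ∎

### 6.2. The choice of a point

**Proposition 11.** *Suppose that $X$ is everywhere locally soluble. There are an extension $F/k$ of odd degree and a point $z\in Z(F)$ that is soluble over every completion and has each of the six types at some place. Moreover, all real places of $k$ split completely in $F(\sqrt d)$.*

*Proof.* Take the data of Proposition 10. Let $g$ be the genus of $C$, and let $N$ be a common multiple of the degrees $[K_x:k(x)]$.

*Step 1: Local divisors.* For $v\in S$, let $\mathcal P_v$ be the group of divisors on $C_{k_v}$ disjoint from $\mathfrak M$, modulo the divisors of functions whose values on $\mathfrak M$ are $N$-th powers. Its degree zero part is compact and locally isomorphic to the group of $k_v$-points of the Jacobian.

If $v$ is real, there is a good real point $x_0$, because $\deg D$ is odd. A complex point minus $2x_0$ lies in the identity component of $\mathcal P_v$. That component is generated by differences of real points near $x_0$. So for every $v\in S$ we can represent $D+\mathrm{div}(h_v)$ in $\mathcal P_v$ by an admissible divisor $z_v$, which uses only real points if $v$ is real.

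Choose an effective sum $H_v$ of good points, real if $v$ is real. We require it to contain the points occurring in $z_v$, at least $2g+1$ distinct good closed points, and the special point if $v$ is one of the six places. After taking multiples, we may assume $\deg H_v=e\deg D$ with $e$ independent of $v$.

By compactness there are arbitrarily large even $m$ for which $m(H_v-eD)$ is as close to zero as we wish, simultaneously for all $v\in S$. The divisor $z_v+mH_v$ is then effective, and its class is close to that of $z_v+meD$.

The Abel–Jacobi map is a submersion in any $2g-1$ distinct points. We can therefore perturb one copy of $H_v$ to make the two classes equal. The map remains a submersion when any two points are held fixed. So a further perturbation within the class makes the divisor reduced, and makes each point generate the field over which it is good.

Put $D_1=(1+me)D$. It has odd degree. We have found $f_v\in H^0(C_{k_v},\mathcal O(D_1))$ whose zero divisor is reduced and consists of good points, and such that $f_v(x)/h_v(x)$ is an $N$-th power for all $x\in\mathfrak M$.

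Fix in advance a place $v_*\notin S$. On the reduction of $C$ at $v_*$, every divisor class of large degree contains a closed point. For large $m$ we can thus choose an integral section $f_{v_*}$ whose reduction has irreducible reduced zero divisor, disjoint from $\mathfrak M$. Add $v_*$ to $S$. The ideles $(f_v(x))_{v\in S}$ still have trivial Artin symbol.

*Step 2: Values on the boundary.* Choose $v_0\notin S$ split completely in all $K_x$. Divide the idele class group of $k(x)$ by the closed subgroup generated by the units outside $S$ and the components above $v_0$. The quotient is compact.

In this quotient, the closed monoid generated by the primes outside $S$ that split completely in $K_x$ is a subgroup. A character that kills it becomes trivial after composition with the norm from $K_x$, since the composite is trivial at almost all primes of degree one. So this subgroup is the kernel of the Artin map.

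Hence there is $b_x\in k(x)^*$, arbitrarily close to $f_v(x)$ for $v\in S$, which outside $S\cup\{v_0\}$ is integral and divisible only by primes split in $K_x$.

*Step 3: A global divisor.* For large $m$, the restriction map $H^0(\mathcal O(D_1))\to H^0(\mathcal O_{\mathfrak M})$ is surjective over $\mathcal O_S$. Apply strong approximation away from $v_0$ to the affine space of sections with values $(b_x)$. We obtain a section $f$ that is integral outside $S\cup\{v_0\}$ and close to $f_v$ for all $v\in S$.

The condition at $v_*$ shows that the zero divisor of $f$ is a single closed point $z$. Its residue field $F$ has odd degree $\deg D_1$. Above $S$ the point $z$ is good, it is real above the real places, and it realizes the six types.

Outside $S\cup\{v_0\}$, the point $z$ can meet $x\in\mathfrak M$ only at a prime dividing $b_x$. These primes split in $K_x$, as do all primes above $v_0$. Proposition 10(1) now gives solubility at all remaining places. ∎

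## 7. Proof of Theorem A

Take $F$ and $z$ from Proposition 11, and $c$ from Proposition 6. Put $F'=F(\sqrt d)$ and $A=E^c$.

In case (2), $A(F')$ has positive rank by hypothesis.

In case (1), the field $F'$ is totally real. The place of type $5$ shows that $A[3]$ is irreducible. A place of type $I_2$ contributes an element of order $3$ to the Galois image. So the image contains $\mathrm{SL}_2(\mathbb F_3)$, and $A[3]$ is absolutely irreducible over $F'(\mu_3)$. By [FLS15, Theorem 3], $A$ is modular. Theorem B shows that $A(F')$ has positive rank.

In both cases the isogeny $\pi$ shows that $J^c(F)$ has positive rank. This group also contains $\ker\pi\cong(\mathbb Z/2)^2$, so $|J^c(F)/2|\ge8$. By Proposition 6(1), the Kummer map is onto $\mathrm{Sel}_2(J^c)$, and $z$ is soluble over $F$. Lemma 1 gives $X(F)\neq\emptyset$.

Since $[F:k]$ is odd, the theorems of Amer, Brumer and Springer give $X(k)\ne\emptyset$; see [CT23, §2]. Weak approximation then follows from [CSS87, Theorem 3.11]. ∎
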